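# A power saving for the cop number of graphs on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected graph of Euler genus $g\ge 2$ has cop number $O(g^{24/25}\log^{C} g)$, for an absolute constant $C$. All previous upper bounds were linear in $g$. In particular, Schröder's conjecture from 2001, that the cop number is at most the orientable genus plus three, holds for all sufficiently large genus.

## 1. Introduction

In the game of Cops and Robber, a team of cops and then a robber choose vertices of a finite connected graph $G$. The two sides alternate, and in a turn each piece of the moving side stays put or crosses an edge. The *cop number* $c(G)$ is the least number of cops that can force one of them to occupy the robber's vertex.

**Previous results.** Aigner and Fromme [1] proved that planar graphs have cop number at most 3. For graphs of orientable genus $\gamma$, the known upper bounds are as follows.

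| Bound | Source |
|---|---|
| $2\gamma+3$ | Quilliot [14] |
| $\lfloor 3\gamma/2\rfloor+3$ | Schröder [15] |
| $(4\gamma+10)/3$ | Bowler, Erde, Lehner and Pitz [5] |
| $(3-\sqrt3+o(1))\gamma\approx 1.268\gamma$ | announced by Erde and Lehner [9] |

Schröder conjectured that $c(G)\le\gamma+3$. This was known only for $\gamma\le3$ (see [5, 12]). Mohar [13] showed that the cop number can be as large as $\gamma^{1/2-o(1)}$ and conjectured that the exponent $1/2$ is correct.

It has been open whether the cop number is even $o(\gamma)$. Bose, Esperet, Hodor, Joret, Micek and Rambaud [4] recently highlighted this question and proved a sublinear bound in terms of the vertex cover number. Very recently, Erde [8] proved that $n$-vertex graphs have cop number $O(n^{3/4}\log n)$; he reports that Geneson obtained essentially the same bound independently. This gives no bound in terms of the genus, since $n$ is unbounded on every surface.

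**New results.**

**Theorem 1.** *There is an absolute constant $C$ such that every connected graph $G$ of Euler genus $g\ge2$ satisfies*
$$c(G)\le C\,g^{24/25}(\log g)^C .$$

The theorem covers orientable and non-orientable surfaces. Since $g\le2\gamma$, it has the following consequence.

**Corollary 2.** *Connected graphs of orientable genus $\gamma\ge1$ have cop number $O(\gamma^{0.97})$. In particular, Schröder's conjecture holds for all sufficiently large $\gamma$.*

We have not optimised the exponent. Mohar's conjecture remains open, as does Schröder's conjecture for a finite but very large range of genera.

**Method.** We start from the key idea in the $O(\sqrt g)$ bound on twin-width by Král', Pekárková and Štorgel [11]. They cut the surface open along $O(g)$ shortest paths. They then split the resulting polygon, by further paths of a breadth-first search tree, into regions that each see few paths. This leaves a skeleton of complexity $O(g)$, to which a square-root bound for general graphs can be applied.

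Section 3 builds such a skeleton with two changes. We cut along a minimum cut graph, as studied by Erickson and Har-Peled [10], which gives metric control. We also stop splitting early, so that there are few enough additional paths to guard permanently. Our square-root bound comes from Erde's entropy argument [8], adapted in Section 6.

The main obstacle is that the entropy argument can only afford a coarse description of the robber's walk. Where the skeleton is dense, a coarse description does not say which path he will touch next. Section 5 overcomes this: pursuing cops force the robber to run almost along shortest paths, and such a robber can be kept out of the dense places most of the time.

## 2. Conventions

Graphs are finite, simple and connected. We write $d$ for distance in $G$ and $B(x,R)$ for a closed ball. A *geodesic* is a shortest path. Walks may pause, and pauses count towards their length. Logarithms have base 2.

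At time $s$ the robber moves to $x_s$, and then the cops move. A cop's position *at time $s$* is her position after this move. She *guards* a set if she catches the robber whenever he is in it. We use three standard facts.

**(F1)** Let $v_0,\dots,v_k$ be a walk, and let $f:V(G)\to\{0,\dots,k\}$ change by at most 1 along each edge. A cop at $v_0$ at time $s$ can be at $v_{f(x_{s'})}$ at all times $s'\ge s+k$. She advances until her index equals $f(x_{s'})$, and then maintains equality. Taking $f=\min\{d(v_0,\cdot),k\}$ shows that a cop at an end of a geodesic of length $k$ can guard it after $k$ steps [1].

**(F2)** A cop who *follows* the robber, always stepping towards him, never lets their distance increase.

**(F3)** Three cops win on every connected planar graph [1].

## 3. The skeleton

**Lemma 3.** *Let $G$ have Euler genus $g\ge2$, and let $2\le b\le g$. There is a set $\Gamma\subseteq V(G)$, partitioned into sets called strands, with the following properties.*

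**(S1)** *$G-\Gamma$ is planar.*

**(S2)** *Each strand is partitioned into at most two geodesics, called legs, and there are at most $8g$ legs. Each leg has a base. Every base is a vertex of degree at least 3 that forms a strand by itself and is its own base. If $\beta(p)$ denotes the base of the leg containing $p$, then*
$$d(p,\beta(p))\le d(p,p')\quad\text{whenever $p,p'\in\Gamma$ lie in different strands.}$$

**(S3)** *There are $O(g/b)$ geodesics, called walls, such that the vertices outside $\Gamma$ and the walls are partitioned into $O(g/b)$ sets, called rooms. No edge joins two different rooms. Each room is assigned $O(b)$ strands, which it is said to see. These contain all its neighbours in $\Gamma$ that are not on walls.*

*Proof.* **The cut graph.** Embed $G$ cellularly in a surface of Euler genus $g$. Regard edge sets as vectors over $\mathbb F_2$. Let $\mathcal Z(\cdot)$ denote the cycle space, and let $\mathcal B$ be the span of the face boundaries. By Euler's formula, $\dim\mathcal Z(G)/\mathcal B=g$.

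Choose a connected subgraph $\Gamma$ with $\mathcal Z(\Gamma)+\mathcal B=\mathcal Z(G)$ and as few edges as possible. We also write $\Gamma$ for its vertex set. By minimality, $\Gamma$ has no vertex of degree 1. Also $\mathcal Z(\Gamma)\cap\mathcal B=0$, since any edge of a nonzero element of this intersection could be deleted. Thus $\dim\mathcal Z(\Gamma)=g$.

Consequently $\Gamma$ has at most $2g-2$ *branch vertices*, of degree at least 3. They are joined by at most $3g-3$ *branches*: paths, possibly closed, whose inner vertices have degree 2 in $\Gamma$. The strands are the single branch vertices and the nonempty interiors of branches.

**Proof of (S2).** Let $p$ be an inner vertex of a branch, and let $\delta(p)$ be its distance along the branch to the nearer end. Let $p'\in\Gamma$ not be an inner vertex of that branch. We claim that
$$\delta(p)\le d(p,p').\tag{1}$$

Let $Q$ be a geodesic from $p$ to $p'$. Since $\Gamma$ is connected and $\mathcal Z(\Gamma)+\mathcal B=\mathcal Z(G)$, there is $A\subseteq E(\Gamma)$ with $A+Q\in\mathcal B$. The odd-degree vertices of $A$ are $p$ and $p'$. Hence $A$ contains the whole subpath $P$ from $p$ to one end of its branch.

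Form $\Gamma'$ by deleting the edges and inner vertices of $P$ and then adding $Q$. The edge set $A+P+Q$ lies in $\Gamma'$, and its odd-degree vertices are the two ends of $P$. So these ends are joined in $\Gamma'$, and $\Gamma'$ is connected.

Each $z\in\mathcal Z(\Gamma)$ contains either none or all of $P$. In the first case $z\in\mathcal Z(\Gamma')$, and in the second $z+A+Q\in\mathcal Z(\Gamma')$. Thus $\mathcal Z(\Gamma')+\mathcal B=\mathcal Z(G)$. Minimality gives $|Q|\ge|P|\ge\delta(p)$, proving (1).

Taking $p'$ to be the nearer end shows that each half of a branch is a geodesic (compare [10]). Split the interior of each branch at its middle into at most two legs, based at the corresponding ends. Make each branch vertex a leg based at itself. Now (1) gives (S2).

**Proof of (S1).** Give each vertex outside $\Gamma$ a *parent*, a neighbour one step closer to $\Gamma$. Following parents from a vertex until $\Gamma$ is reached gives its *vertical path*, which is a geodesic. Let $\Gamma^+$ be $\Gamma$ together with all parent edges. It is a connected spanning subgraph with cycle space $\mathcal Z(\Gamma)$.

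Triangulate the faces of $G$ by auxiliary diagonals, allowing loops and parallel edges. These diagonals are not used for distances or moves. As in the tree–cotree decomposition [7], let $D$ be the dual graph on the triangles that uses only edges outside $\Gamma^+$.

The graph $D$ is connected. Otherwise one of its components would be a union of faces of $G$ whose boundary is a nonzero element of $\mathcal Z(\Gamma)\cap\mathcal B$. By Euler's formula, $D$ has one edge fewer than it has vertices, so it is a tree.

Gluing the triangles along $D$ therefore gives a polygon $\Pi$, whose boundary is the unique facial walk of $\Gamma^+$. Deleting leaves one at a time shows that $\Gamma$ also has a single face, which is a disc. This proves (S1). Ignoring parent edges, the boundary of $\Pi$ consists of at most $6g$ consecutive traversals of branches.

**Proof of (S3).** For each traversal, put a token on the triangle containing its first side. Root $D$ and process it from the leaves upwards. The *load* of a triangle is its number of tokens plus a contribution from each child: 1 if the edge to that child has been cut, and the child's load otherwise. Cut the edge above a triangle if its load is at least $b$. Call the resulting components *pieces*.

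All loads are at most $3b+3$. So each piece has $O(b)$ tokens and $O(b)$ incident cut edges. If $e$ edges are cut, summing the loads at the tops of the pieces gives $be\le 6g+e$. Hence $e=O(g/b)$.

The sides of $\Pi$ belonging to one piece form $O(b)$ intervals. Every traversal met by an interval, except possibly the first, starts in that interval. Thus each piece has sides on only $O(b)$ branches.

Each cut edge of $D$ is dual to an edge of the triangulation. Let the walls be the vertical paths of the ends of these edges. If a vertex is on no wall, then neither are its children.

Let $v$ be on no wall. We claim that two consecutive triangles around $v$ lie in the same piece, unless the edge between them belongs to $\Gamma$ or joins $v$ to its parent. For $v\notin\Gamma$ there is only one exceptional edge, so the claim implies that all triangles at $v$ lie in one piece. We prove the claim by induction from children to parents. An edge at $v$ outside $\Gamma^+$ is not cut, because $v$ is on no wall. For an edge to a child, all triangles at that child lie in one piece by induction.

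The room of a piece consists of the vertices outside $\Gamma$ and the walls whose triangles lie in that piece. Adjacent vertices share a triangle, so no edge joins two rooms.

Finally, suppose that $v\in\Gamma$ is on no wall and has a neighbour in a room. The corresponding piece contains a triangle at $v$. By the claim, it also has a side on an edge of $\Gamma$ at $v$. So $v$ lies on one of the $O(b)$ branches of that piece, and each branch meets at most three strands. ∎

For $x$ on no wall, let $\mathcal S(x)$ consist of the strand of $x$ if $x\in\Gamma$, and of the strands seen by its room otherwise. By (S3):

**(S4)** If a walk starts at $x$ and avoids the walls, then its first vertex in $\Gamma$ lies in one of the $O(b)$ strands of $\mathcal S(x)$.

We also need a density net, in the spirit of [6].

**Lemma 4.** *For every $K\ge1$ there is a nonempty set $W$ of at most $1+8g/K$ bases such that, whenever $5R<d(x,W)$, fewer than $K$ legs have their base in $B(x,R)$.*

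*Proof.* If there are fewer than $K$ legs, take any one base. Otherwise, for each base $v$, let $R_v$ be least such that at least $K$ legs have their base in $B(v,R_v)$. Scan the bases by increasing $R_v$, and put $v$ in $W$ if its ball is disjoint from those already chosen. Then $|W|\le8g/K$, and $d(v,W)\le2R_v$ for every base $v$.

If at least $K$ legs have their base in $B(x,R)$, then any such base $v$ has $R_v\le2R$. Hence $d(x,W)\le5R$. ∎

## 4. The strategy

Guarding every leg and using (F3) gives $c(G)\le8g+3$. We may therefore assume that $g$ exceeds a suitable absolute constant. Choose powers of two $L$ and $b$, and define $N$, by
$$\log g\le L<2\log g,\qquad g^{1/25}\le b<2g^{1/25},\qquad N=b^2L^{10}.$$
The notation $\tilde O$ hides constant powers of $L$. We shall use $\tilde O(g/b)$ cops.

### 4.1 Subdividing

Replace every edge by a path of odd length $k=20N+1$. This preserves the Euler genus. It also does not decrease the cop number [3], for the following reason. Simulate each move of the original robber by $k$ moves in the subdivision, and keep each real cop at the original vertex nearest to her simulated copy. During $k$ moves this nearest vertex moves a distance less than $2k$, so the real moves are legal. A simulated cop who catches the robber stays with him, and so her real copy catches him too.

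From now on $G$ is the subdivided graph. It has one further useful property.

**(F4)** If $v$ has degree at least 3, then one cop can eventually guard $B(v,5N)$.

Indeed, this ball is a tree. Map each vertex at distance $i\le10N$ from $v$ to the vertex on the same subdivided edge at distance $\min\{i,10N-i\}$ from $v$. Map all other vertices to $v$. This map does not increase distances and fixes the ball. The cop catches the robber's image in the tree and then stays on it.

### 4.2 Scales and approaches

Fix a skeleton from Lemma 3, and apply Lemma 4 twice.

- With $K=g/b$ we obtain $O(b)$ *stations*. Let $\rho(x)$ be the distance from $x$ to the nearest station.
- With $K=b^4$ we obtain $O(g/b^4)$ *depots*. Let $\sigma(x)$ be the distance from $x$ to the nearest depot.

A *scale* is a power of two $\Delta\ge N$. Each scale has the following integer lengths, listed in increasing order.

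| Length | Role |
|---|---|
| $u=\Delta/N$ | size of a gate |
| $h=Lu$ | time between observations |
| $\lambda=L^3u$ | threshold for density |
| $m=L^5u$ | permitted detour |
| $w=bL^7u$ | range of a depot |
| $\tau=b^2L^8u=\Delta/L^2$ | length of a period |

At scale $\Delta$, split each leg into consecutive paths of $u$ vertices, the last possibly shorter. Call these *gates*, and choose one end of each gate as its *anchor*. Since legs are geodesics, a ball of radius $R\ge u$ meets $O(R/u)$ gates of each leg. By (F1), a cop at distance $R$ from a gate can guard it within $R+2u$ steps.

A leg is *active* if its base $v$ satisfies $\Delta/(2L)\le\rho(v)\le5\Delta$. Let $n_\Delta$ be the number of active legs. Each leg is active at $O(\log L)$ scales, so
$$\sum_\Delta n_\Delta=\tilde O(g).\tag{2}$$

A *contact* of a walk is a time $s$ with $x_s\in\Gamma$.

**Definition.** A *$\Delta$-approach* is a walk $x_0,\dots,x_t$ avoiding the walls such that:

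- $\Delta\le t<3\Delta$;
- $t$ is a contact and $\rho(x_t)\le4\Delta/L$;
- every contact $s<t$ has $\rho(x_s)>\Delta/L$.

A contact $s<t$ is *dense* if $\sigma(x_s)\le\lambda$. The approach is *sparse* if its dense contacts can be covered by $3bL^2$ time intervals of length $10w$.

The next two propositions are proved in Sections 5 and 6. Their strategies run for $3\Delta$ steps and do not need to know $t$. Apart from the residents, the team sizes do not depend on $\Delta$.

**Proposition 5.** *For every scale $\Delta$, the following cops have a strategy that catches every robber who follows a non-sparse $\Delta$-approach:*

1. *$O(L^5n_\Delta/b)$ residents, who need a finite preparation and can then stay ready indefinitely;*
2. *$\tilde O(b^3)$ cops at each depot at time 0;*
3. *$\tilde O(g/b)$ pursuers, each within distance $m/2$ of the robber at time 0.*

**Proposition 6.** *For every scale $\Delta$, a team with $\tilde O(g^{1/2}b^{21/2})$ cops at each station at time 0 has a strategy that catches every robber who follows a sparse $\Delta$-approach.*

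A full depot team has $\tilde O(g/b)$ cops. A full station team has $\tilde O(g^{1/2}b^{23/2})$ cops, which is also $\tilde O(g/b)$ by the choice of $b$.

### 4.3 Proof of Theorem 1

Suppose that the robber is never caught by the following strategy.

**Permanent cops.** Guard all walls. Using (F4), guard the ball of radius $5N$ around each station. Prepare the residents of all scales. By (2), this takes $\tilde O(g/b)$ cops. Afterwards the robber avoids the walls and always has $\rho>5N$.

Three further cops play the planar strategy in whichever component of $G-\Gamma$ contains the robber. By (S1) and (F3), they force contacts at arbitrarily late times.

**Approaches are unavoidable.** Start a clock at any moment, and put $\rho_0=\rho(x_0)$. Since $\rho$ is bounded, there is a first contact $t^*$ with $\rho(x_{t^*})\le t^*/L$. Let $\Delta$ be the power of two with $2\Delta\le t^*<4\Delta$. Then
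$$5N<\rho_0\le t^*+t^*/L\le5\Delta .$$
So $\Delta$ is a scale with $\Delta\ge\rho_0/5$. By the choice of $t^*$, the walk $x_\Delta,\dots,x_{t^*}$ is a $\Delta$-approach, after shifting time by $\Delta$.

**Trials.** In a *trial*, the cops start a clock. For every scale $\Delta\ge\rho_0/5$, they run the strategy of Proposition 6 during $[\Delta,4\Delta]$. Three station teams suffice in rotation: the team used at scale $\Delta$ is home by time $7\Delta$ and is next needed at time $8\Delta$.

Since the robber survives, his approach is not sparse, so it has a dense contact. At this contact he is on a vertex $x$ with $\sigma(x)\le\lambda$ and $\rho(x)>\Delta/L$. Thus every trial forces him to visit a vertex $x$ with
$$\sigma(x)\le\kappa\rho(x),\qquad\text{where }\kappa=L^4/N.\tag{3}$$

**Recruiting pursuers.** Take $4+\log N$ teams of pursuers, each of the size required in Proposition 5, and let them all follow the robber. Put one spare cop at each depot. Keep three depot teams and three further station teams at home for the final phase.

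Run a trial until the robber is at a vertex $x$ satisfying (3). If some pursuer is farther than $\kappa\rho(x)$ from him, exchange her role with that of the spare cop at the depot nearest to $x$. Wait until the new spare cop and the trial teams are home, and repeat.

By (F2), the sum of the pursuers' distances to the robber never increases. Each exchange decreases it. So eventually the robber is at a vertex $x$ with every pursuer within distance $\kappa\rho(x)$.

**Final phase.** Restart the clock at this moment, so that $\rho_0=\rho(x)$. For every scale $\Delta\ge\rho_0/5$, run the strategies of both propositions during $[\Delta,4\Delta]$. Use the reserved station and depot teams in rotation as above. Each scale has its own residents. The pursuer teams also rotate, and follow the robber when not in use.

We check that the pursuers are always close enough. At its first use, a team is within distance
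$$\kappa\rho_0\le5\kappa\Delta=5L^4u\le m/2 .$$
After use at scale $\Delta$, it is within distance $m/2+6\Delta\le7\Delta$. It is next used at scale $16N\Delta$, where the permitted distance is at least $8\Delta$.

The robber follows an approach at one of these scales. Proposition 5 or Proposition 6 catches him, a contradiction. We used $\tilde O(g/b)=\tilde O(g^{24/25})$ cops. ∎

## 5. Proof of Proposition 5

Fix $\Delta$. We describe the strategy and show that any approach the robber survives is sparse. In this section, contacts are always earlier than $t$.

A contact $s$ is *shallow* if $d(x_s,\beta(x_s))\le8m$. Depots are bases, so (S2) gives $d(x_s,\beta(x_s))\le\sigma(x_s)$. Hence every dense contact is shallow.

Every contact has $\Delta/L<\rho(x_s)\le4\Delta$, so shallow contacts occur on active legs. Call a gate *shallow* if its leg is active and the gate is within distance $8m$ of the base of that leg. Each active leg has $O(L^5)$ shallow gates, and every shallow contact occurs in a shallow gate.

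### Step 1. The robber must run almost straight

Divide $[0,3\Delta)$ into $3L^2$ *periods* of length $\tau$. Give each period its own squad of $O(L^5g/b)$ pursuers. The squad follows the robber until its period starts, at time $s_0$. If fewer than $g/b$ legs have their base in $B(x_{s_0},2\tau)$, it then sends one cop to guard each shallow gate of these legs.

Suppose that $s$ is a shallow contact in this period. Then $\rho(x_{s_0})>\Delta/L-\tau>10\tau$, so the squad was deployed, by Lemma 4. Also $\beta(x_s)\in B(x_{s_0},2\tau)$. The gate of $x_s$ is therefore guarded from time
$$s_0+m/2+d(x_{s_0},x_s)+2u$$
onwards. As the robber survives, $s-s_0\le d(x_{s_0},x_s)+m$.

Apply this to the last shallow contact $s_1$ of the period. The triangle inequality gives
$$d(x_s,x_{s'})\ge s'-s-m\qquad\text{for }s_0\le s\le s'\le s_1.\tag{4}$$

### Step 2. Dense contacts are preceded by predictable ones

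Join two active legs if their bases are within distance $24m$. We decompose this auxiliary graph by ball growing [2].

Choose a vertex of the remaining graph. Take the least $i$ for which the sphere of radius $i+1$ around it has at most $1/b$ times as many vertices as the ball of radius $i$. Remove the ball as a *cluster*, discard the sphere, and repeat. Since $(1+1/b)^b\ge2$, we always have $i\le b\log(8g)$.

At most $n_\Delta/b$ legs are discarded, and a resident guards each of them. Adjacent undiscarded legs belong to the same cluster. The positions of any two shallow contacts in one cluster are at distance at most
$$48mb\log(8g)+16m\le w/2.\tag{5}$$

Call a shallow contact $s\ge8m$ *announced* if all contacts in $[s-8m,s]$ occur in the same strand.

**Claim A.** *If $s\ge s_0+10w$ is a dense contact in the period starting at $s_0$, then there is an announced contact $s^*\in[s-w,s]$ with $\sigma(x_{s^*})\le w$.*

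*Proof.* If a shallow contact at time at least $8m$ is not announced, then some contact in the preceding $8m$ steps occurs in a different strand. By (S2), that earlier contact is shallow too. The two bases are within distance $24m$, and neither leg is discarded, because the robber survives. So both legs lie in the same cluster.

Iterate this backwards from $s$. By (4) and (5), every contact so obtained in $[s_0,s]$ is at least $s-w/2-m$. The next one is then at least $s-w/2-9m\ge s_0$. Thus the process stays in $[s-w,s]$ and stops at an announced contact $s^*$. By (5), $\sigma(x_{s^*})\le\lambda+w/2\le w$. ∎

### Step 3. Two cops watch $b$ gates

Call a gate *supplied* if it is shallow and within distance $w$ of a depot. A *chain* is a set of $b$ supplied gates such that:

- they are at pairwise distance at least $4w$;
- they are all met by one walk $v_0,\dots,v_k$ with $k\le d(v_0,v_k)+m$.

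Fix a maximal family of pairwise disjoint chains, with one such walk for each. Call the gates in these chains *covered*. The family has $O(L^5n_\Delta/b)$ members.

Give each chain in the family two residents. When the robber is at $x$, they stand on its walk at the indices $d(v_0,x)-5m$ and $d(v_0,x)+5m$, truncated to $[0,k]$. By (F1), they can reach and maintain these positions.

Suppose that $x$ is within distance $8m$ of a gate of the chain, and let $v_i$ lie in that gate. Since $i-m\le d(v_0,v_i)\le i$, we have
$$|d(v_0,x)-i|\le9m+u\le10m .$$
So one of the two residents is within distance $5m$ of $v_i$. She can guard the gate within $7m$ steps.

At each time $s'<3\Delta$ divisible by $m$, the cops inspect every covered gate that lies in a strand of $\mathcal S(x_{s'})$ and is within distance $8m$ of $x_{s'}$. If its chain is still open, they *close* the chain as follows:

- one of its residents goes to guard the inspected gate;
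- for each other gate of the chain, a cop from a nearest depot goes to guard it.

These cops then remain on guard. The depot cops need at most $w+2u$ steps, while the robber is at distance at least $4w-8m-u$ from their gates. So they are ready before he can arrive.

There are $3\Delta/m=3b^2L^5$ inspections, each involving $O(bL^5)$ gates. Thus $O(b^3L^{10})$ chains are closed in total. A depot serves at most one gate of each chain, since these gates are at least $4w$ apart. Hence $\tilde O(b^3)$ cops per depot suffice.

**Claim B.** *No announced contact occurs in a covered gate.*

*Proof.* Suppose that the announced contact $s$ does. Let $s'$ be the multiple of $m$ in $(s-8m,s-7m]$. The first contact at or after $s'$ occurs in the strand of $x_s$. By (S4), this strand belongs to $\mathcal S(x_{s'})$.

The gate of $x_s$ is therefore inspected at time $s'$, and its chain is closed at that time or earlier. Whether a resident or a depot cop was sent to this gate, it is guarded at time $s$. So the robber is caught, a contradiction. ∎

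### Step 4. Conclusion

Suppose that the dense contacts of some period cannot be covered by $b$ intervals of length $10w$. Covering greedily, beginning with $[s_0,s_0+10w]$, we find $b$ dense contacts after $s_0+10w$ that are pairwise more than $10w$ apart in time.

Claim A gives $b$ announced contacts in $[s_0,s_1]$, pairwise at least $9w$ apart in time, whose gates are supplied. By (4), these gates are at pairwise distance at least $9w-m-2u\ge4w$. Again by (4), the robber's own walk from time $s_0$ to time $s_1$ shows that they form a chain. By Claim B, none of them is covered. This contradicts the maximality of the family.

So $b$ intervals suffice in each of the $3L^2$ periods, and the approach is sparse. ∎

## 6. Proof of Proposition 6

We adapt Erde's method [8]. A cop walks backwards along her prediction of the robber's route. An averaging argument shows that she pays only half of the entropy of a position. A greedy covering then turns success against random robbers into a winning strategy.

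### 6.1 A guessing lemma

The following is a variant of the prediction lemma in [8]. We write $H$ for entropy, $I$ for mutual information and $\mathrm{KL}$ for relative entropy.

Let $\omega_0,\dots,\omega_q$, $Y_0,\dots,Y_q$ and $Z$ be random variables on a finite probability space, with $Y_0$ constant. Put $F_i=(\omega_0,\dots,\omega_i)$. A guesser, using independent randomness, proceeds as follows.

- She sets $\hat Y_0=Y_0$.
- On seeing $F_i$, she draws $\hat Y_i$ from the law of $Y_i$ given $F_i$ and $Y_{i-1}=\hat Y_{i-1}$.
- Finally, she draws $\hat Z$ from the law of $Z$ given $F_q$ and $Y_q=\hat Y_q$.

If a conditioning event has probability zero, she gives up and outputs a failure symbol from then on.

**Lemma 7.** *We have $\Pr(\hat Z=Z)\ge2^{-E}$, where*
$$E=\sum_{i=0}^{q-1}I(Y_i;\omega_{i+1}\mid F_i)+H(Z\mid F_q).$$

*Proof.* Let $\pi_i$ and $\mu_i$ be the laws of $Y_i$ and $\hat Y_i$ given $F_i$. Put $D_i=\mathbb E\,\mathrm{KL}(\pi_i\|\mu_i)$, so that $D_0=0$.

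Let $\pi_i'$ be the law of $Y_i$ given $F_{i+1}$. The law of $\hat Y_i$ given $F_{i+1}$ is still $\mu_i$, and
$$\mathbb E\,\mathrm{KL}(\pi_i'\|\mu_i)
=\mathbb E\log\frac{\pi_i'(Y_i)}{\pi_i(Y_i)}+\mathbb E\log\frac{\pi_i(Y_i)}{\mu_i(Y_i)}
=I(Y_i;\omega_{i+1}\mid F_i)+D_i .$$
The laws $\pi_{i+1}$ and $\mu_{i+1}$ are the images of $\pi_i'$ and $\mu_i$ under the same Markov kernel. By the data-processing inequality, $D_{i+1}\le D_i+I(Y_i;\omega_{i+1}\mid F_i)$.

Likewise, if $\pi$ and $\mu$ are the laws of $Z$ and $\hat Z$ given $F_q$, then $\mathbb E\,\mathrm{KL}(\pi\|\mu)\le D_q$. Given $F_q$, the variables $Z$ and $\hat Z$ are independent. By Jensen's inequality,
$$\Pr(\hat Z=Z)=\mathbb E\,\mu(Z)\ge2^{\mathbb E\log\mu(Z)}\ge2^{-H(Z\mid F_q)-D_q}\ge 2^{-E}.\qquad∎$$

### 6.2 Recording an approach

Fix $\Delta$. Classify the sparse approaches by a station $a$ nearest to $x_t$, and by the integer $T$ for which $Th$ is the largest multiple of $\Delta/L$ not exceeding $t$. There are at most $2L$ classes per station, and each will get its own cops.

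Fix a class and put $T'=T+6b^2L^8$. Then
$$b^2L^9\le T<3b^2L^9,\qquad T'\le(1+6/L)T,\qquad T'h>t+5\Delta/L .$$

The approach lies in $B(a,4\Delta)$, and each of its vertices is within distance $3\Delta$ of $\Gamma$. So all gates used below meet $B(a,7\Delta)$. Call such gates *local*. Each leg has $O(N)$ local gates.

Fix a geodesic for each ordered pair of vertices. For a contact $s$, let $z(s)$ be the anchor of the gate containing $x_s$. For $s\le t$, let $s^+$ be the first contact at or after $s$. Let $s^-$ be the last contact at or before $s$, if there is one.

The *record* of the approach consists of three sequences.

- **Observations.** For $0\le i\le T$, let $\omega_i$ consist of the room of $x_{ih}$ (blank if $x_{ih}\in\Gamma$) and a gate nearest to $x_{ih}$, with ties broken by a fixed rule. The cops know $\omega_i$ at time $ih$.
- **Targets.** For $0\le j\le T$ and $s=jh$, let $Z_j$ consist of the gate containing $x_{s^+}$ and the integer $\lfloor s^+/h\rfloor$.
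- **Waypoints.** For $0\le j\le T'$ and $s=jh$, obtain $y_j$ by walking $u\lfloor(s-s^-)/u\rfloor$ steps along the fixed geodesic from $z(s^-)$ to $z(s^+)$, stopping if its end is reached. If $s^-$ does not exist, put $y_j=z(s^+)$. If $s>t$, use $s^-=t$ and use $a$ in place of $z(s^+)$.

Records have the following four properties.

**(R1)** *If $Z_j=(P,k)$, then $y_j$ is within distance $(k+1-j)h+3u$ of the anchor of $P$.*

Any two contacts satisfy $d(z(s),z(s'))\le|s-s'|+2u$. Hence, for $s=jh$,
$$d(y_j,z(s^-))\le s-s^-,\qquad d(y_j,z(s^+))\le s^+-s+3u,\tag{6}$$
whenever the contact in question exists. The second inequality gives (R1).

**(R2)** *We have $y_{T'}=a$, and $d(y_j,y_{j+1})\le h+5u$ for all $j<T'$.*

The first statement follows from $T'h-t>5\Delta/L$ and $d(z(t),a)\le4\Delta/L+u$. For the second, suppose first that $[jh,(j+1)h]$ contains no contact. Then the two waypoints are equal or lie at most $h$ apart on the same geodesic. Otherwise, let $s$ and $s'$ be the first and last contacts in this interval. By (6), the distance is at most
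$$(s-jh+3u)+(s'-s+2u)+((j+1)h-s')=h+5u .$$

**(R3)** *All waypoints in the class belong to a fixed set of size $M=O(gbN^3)$.*

There are $O(gN)$ anchors of local gates, and $O(gN^2)$ possible waypoints with $jh>t$. In the remaining case $s^-<s<s^+$, and the robber stays in one room between the two contacts. Both contacts occur in strands seen by that room. There are $O(g/b)$ rooms, $O(b^2N^2)$ pairs of local gates for each room, and $O(N)$ positions on each geodesic. This proves (R3).

In particular, each entry of a record has $2^{O(L)}$ possible values. So the class has at most $2^{O(TL)}$ records.

**(R4)** *There are lists $\mathcal L_j(\omega)$ of size $O(bN^2)$ such that every record satisfies $Z_j\in\mathcal L_j(\omega_{j-20})$ for all but $O(T/L)$ indices $j\in[20,T]$.*

Let $\mathcal L_j(\omega)$ contain the pairs $(P,k)$ of two kinds:

1. $P$ is a local gate in a strand seen by the observed room, and $0\le k\le3\Delta/h$.
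2. $P$ contains a vertex $p$ with $\sigma(p)>\lambda$ within distance $5Lh$ of the observed gate, and $j\le k\le j+L$.

There are $O(bN^2)$ pairs of the first kind. For the second kind, fix one such vertex $p$, if any exists. All the gates in question meet $B(p,11Lh)$. Unless the legs meeting this ball all belong to one strand, (S2) puts their bases in $B(p,33Lh)$. Since $165Lh<\lambda<\sigma(p)$, Lemma 4 shows that there are at most $b^4$ such legs. Each contributes $O(L^2)$ gates. So there are $O(b^4L^3)=O(bN^2)$ pairs of the second kind.

Put $s=jh$. If there is no contact in $[s-20h,s)$, then $Z_j$ is of the first kind by (S4).

Suppose instead that $s^+\le s+Lh$, and that $s^+$ is neither dense nor equal to $t$. Both $x_{s^+}$ and the observed gate are within distance $(L+20)h$ of $x_{s-20h}$. So $Z_j$ is of the second kind.

This leaves two types of exceptional index.

- The interval $[s,s+Lh]$ contains a dense contact or $t$. By sparseness, the number of such indices is at most
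$$(3bL^2+1)(10w/h+L+2)=O(b^2L^8)=O(T/L).$$
- There is a contact in $[s-20h,s)$ but none in $[s,s+Lh]$. Then $s$ lies within $20h$ of the start of a gap longer than $Lh$ between consecutive contacts. There are $O(T/L)$ such gaps, each accounting for at most 20 indices.

This proves (R4).

### 6.3 One cop against a random record

Take the uniform distribution on any nonempty set of records of the class. Put $\alpha=L/(L+5)$, so that $h+5u=h/\alpha$. The real interval
$$\Theta=[\,T',\,(1+\alpha)T-30\,]$$
has length $|\Theta|=(1-O(1/L))T$. For $\theta\in\Theta$, define the nonincreasing sequence
$$j_i=\min\{T',\lceil\theta-\alpha i\rceil\},\qquad i\ge0 .$$
Let $q$ be the least index with $j_q\le q+20$, and put $J=j_q$.

We have $j_0=T'$, and $j_i-i$ drops by 1 or 2 at each step. Thus $J-q\in\{19,20\}$. Since $j_{T-20}\le T$, we have $q\le T-20$ and $J\le T$. It follows that $J=\lceil\theta-\alpha q\rceil\ge T'-J$, so $J\ge T/2$.

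Apply Lemma 7 with $Y_i=y_{j_i}$ and $Z=Z_J$. Note that $Y_0=a$ is constant.

**A correct guess catches the robber.** A cop starts at $a$ and draws $\hat Y_i$ at time $ih$. She visits $\hat Y_1,\dots,\hat Y_q$ in order along geodesics, waiting whenever the next vertex is not yet known. She then goes to guard the gate named in $\hat Z$.

Unless she gives up, each pair $(\hat Y_{i-1},\hat Y_i)$ occurs as $(y_{j_{i-1}},y_{j_i})$ in some record. By (R2), these two vertices are at distance at most $(j_{i-1}-j_i)h/\alpha$. Also $j_{i-1}-j_q\le\alpha(q-i+1)+1$. She therefore reaches $\hat Y_q$ by time
$$\max_{1\le i\le q}\bigl(ih+(j_{i-1}-j_q)h/\alpha\bigr)\le(q+3)h\le(J-16)h .$$

Suppose that $\hat Z=Z_J=(P,k)$. The pair $(\hat Y_q,\hat Z)$ occurs as $(y_J,Z_J)$ in some record. By (R1) and (F1), she guards $P$ from time
$$(J-16)h+(k+1-J)h+4u\le kh$$
onwards. The robber is in $P$ at some time between $kh$ and $t$, so he is caught. This holds for every approach with the given record.

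**Some $\theta$ gives a good chance.** We average the exponent $E$ of Lemma 7 over a uniformly chosen $\theta\in\Theta$.

Terms with $j_i=T'$ vanish, since $y_{T'}$ is constant. All other terms have $T/2\le j_i<T'$. For fixed $i$ and $j<T'$, the probability that $j_i=j$ is at most $1/|\Theta|$. For fixed $j$, the chain rule and (R3) give
$$\sum_{i=0}^{T-1}I(y_j;\omega_{i+1}\mid F_i)\le H(y_j)\le\log M .$$
As $\log M=O(L)$, the average of the sum in $E$ is at most
$$\frac{T'-T/2}{|\Theta|}\log M=\tfrac12\log M+O(1).\tag{7}$$

For the last term, let $\varepsilon_j=\Pr\bigl(Z_j\notin\mathcal L_j(\omega_{j-20})\bigr)$. By (R4), $\sum_j\varepsilon_j=O(T/L)$. Revealing first whether $Z_j$ is in its list gives
$$H(Z_j\mid\omega_{j-20})\le\log(bN^2)+O(1)+O(L)\,\varepsilon_j .$$
The history $F_q$ includes $\omega_{J-20}$. Moreover, $J=j$ forces $q\in\{j-19,j-20\}$ and $\lceil\theta-\alpha q\rceil=j$. So $J=j$ has probability at most $2/|\Theta|=O(1/T)$. Hence the average of $H(Z_J\mid F_q)$ is at most
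$$\log(bN^2)+O(1).\tag{8}$$

By (7), (8) and Lemma 7, for some $\theta$ the guess is correct with probability at least
$$\eta=\Omega\!\left(\frac1{\sqrt M\,bN^2}\right).$$
The implied constant is absolute. Fixing the cop's random choices suitably gives a deterministic strategy that guesses correctly on at least an $\eta$-fraction of the chosen records.

### 6.4 Covering all records

Apply Section 6.3 repeatedly to the records on which no cop chosen so far guesses correctly. There are at most $2^{O(TL)}$ records, so $O(TL/\eta)$ cops cover the class.

We have $T=\tilde O(b^2)$, $M=\tilde O(gb^7)$ and $bN^2=\tilde O(b^5)$. Summing over the at most $2L$ classes of a station, the number of cops needed there is
$$\tilde O\bigl(b^2\cdot g^{1/2}b^{7/2}\cdot b^5\bigr)=\tilde O\bigl(g^{1/2}b^{21/2}\bigr).$$
This proves Proposition 6 and completes the proof of Theorem 1. ∎
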